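\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Rb}{\mathbb R}
\newcommand*{\om}{\omega}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\vp}{\varphi}
\newcommand*{\te}{\theta}
\newcommand*{\tl}{\theta_{\mathrm l}}
\newcommand*{\tr}{\theta_{\mathrm r}}
\newcommand*{\Ev}{\mathbf E}
\newcommand*{\Pv}{\mathbf P}
\newcommand*{\di}{\,\mathrm d}
\newcommand*{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Universal shape of weak shocks\\ in a class of domain growth models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The microscopic shape of a shock is known for a few solvable particle systems. We consider the bricklayers' models with an arbitrary nonconstant rate function of at most exponential growth, and a shock of small strength $\ve$ at a slope where the flux has positive second derivative. We prove that the wall, as seen from the bottom of the shock and averaged in law over a long time, has a limit on length scale $\ve^{-2}$ and height scale $\ve^{-1}$. Time may be sent to infinity before $\ve$ is sent to zero. The limit is the same for all the models: it is the sum of a Brownian motion and an independent two-sided Bessel process with drift, seen from its minimum. The defect tracer is found within distance of order $\ve^{-2}$ of the bottom. As a step of the proof we show that the models converge to the KPZ fixed point.
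\end{abstract}

\noindent{\bf Key-words:} shock profile; universality; second class particle; KPZ fixed point.

\section*{Introduction}

On the Euler scale, a one-dimensional particle system with one conserved quantity obeys a conservation law
\[
\frac{\partial u}{\partial t}+\frac{\partial J(u)}{\partial x}=0 .
\]
Where $J$ is strictly convex, a downward jump of $u$ travels as a shock. The equation does not tell what happens inside the jump. For asymmetric simple exclusion, a stationary state seen from a second class particle was constructed in \cite{fks} and computed in \cite{djls,dls}. In more general attractive systems the second class particle follows the shock on the Euler scale \cite{rez}. Bal\'azs \cite{bal} found a shock of product form in the bricklayers' model with exponential rates, for one particular strength, and showed that no other rates or strengths allow that form. Later exact descriptions, such as \cite{bfkr,b26,sy}, also rest on the algebraic structure of special models.

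For general rates no formula is expected. One can ask instead whether weak shocks, which are wide, forget the rates. We show that they do. In every bricklayers' model, at every slope with $J''>0$, the rescaled wall around a weak shock converges to
\begin{equation}
S(x)=B(x)+\rho(x),\qquad \rho(x)=\bigl|\mathbf B(x)+(2x,0,0)\bigr|,\qquad x\in\Rb,\label{eq:S}
\end{equation}
seen from its lowest point. Here $B$ and $\mathbf B$ are independent two-sided standard Brownian motions in dimensions one and three. The statement is Theorem \ref{tm:main}. It holds for time averages over any period much longer than $\ve^{-3}$, and so it covers the long-time state of a shock of fixed small strength. To our knowledge, this shape has not been identified before in any model without a solvable structure.

The first half of the proof gives convergence to the KPZ fixed point \cite{mqr}. Earlier proofs of such convergence, see \cite{mqr,qs,vir,wu,ach}, treat solvable models or perturbations of them. Among bricklayers' models, even the order of the fluctuations was known only for exponential rates \cite{bks}. We use the fact that the law of a valley-shaped wall keeps a decreasing density. This yields two inequalities in opposite directions. One comes from a Karlin--McGregor determinant \cite{km}. The other comes from the Cole--Hopf transformation, in the spirit of \cite{bg}, and a static form of the second order Boltzmann--Gibbs principle of \cite{gj}. Our reference measure is an analogue of the exponential weighting in \cite{ejs}. Convergence to the fixed point only concerns times of order $\ve^{-3}$. The second half of the proof reaches arbitrarily long times by examining how fast the bottom of the valley rises.

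The paper is arranged as follows.

\noindent Section \ref{sc:model} introduces the models and the scaling.

\noindent Section \ref{sc:val} treats monotone densities and the determinantal inequality.

\noindent Section \ref{sc:she} compares the wall with the stochastic heat equation.

\noindent Section \ref{sc:lim} identifies the limiting dynamics and its stationary shock.

\noindent The main theorem is stated and proved in section \ref{sc:main}, where we also locate the defect tracer.

\section{The bricklayers' model}\label{sc:model}

\subsection{Rates and product measures}

A wall is a sequence $h\in\Zb^\Zb$ of column heights, with slopes $\om_i=h_{i-1}-h_i$. Column $i$ receives a brick at rate
\begin{equation}
r(\om_i)+r(-\om_{i+1}).\label{eq:rate}
\end{equation}
Throughout, $r:\Zb\to(0,\infty)$ is nondecreasing and nonconstant, $r(z)r(1-z)=1$, and $r(z)\le e^{Cz}$ for $z\ge1$. The weight $w(z)=1/(r(1)\cdots r(|z|))$ is log-concave and satisfies
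\[
w(z-1)=r(z)w(z),\qquad w(z+1)=r(-z)w(z).
\]
For $|\te|<\lim_{z\to\infty}\log r(z)$, let $\mu^{(\te)}(z)$ be the probability proportional to $e^{\te z}w(z)$, and let $u(\te)$ be its mean. Under $\mu^{(\te)}$ the variables $r(\pm\om)$ have mean $e^{\pm\te}$ and finite moments of all orders. The flux is $J(u(\te))=2\cosh\te$. The \emph{step measure} with parameters $\tl,\tr$ is the product measure with marginals $\mu^{(\tl)}$ for $i\le0$ and $\mu^{(\tr)}$ for $i\ge1$.

\subsection{Finite and infinite systems}

For walls on the columns $-n,\dots,n$ put
\[
W_{-n}=e^{\tl h_{-n}},\quad W_i=w(\om_i)\ \ (-n<i\le n),\quad W_{n+1}=e^{-\tr h_n},\quad m_n=\prod_iW_i .
\]
With $e_i$ standing for one brick on column $i$, define
\[
c_i^\pm(h)=\frac{W_i(h\pm e_i)}{W_i(h)}+\frac{W_{i+1}(h\pm e_i)}{W_{i+1}(h)} .
\]
The \emph{finite system} adds bricks at the rates $c_i^+$, which agree with \eqref{eq:rate} except at the two ends. It does not explode, since the highest columns grow at bounded rates. The \emph{reversed system} removes bricks at the rates $c_i^-$. It is the image under $h\mapsto-h$ of the finite system with parameters $-\tl,-\tr$. Call the two generators $L^+$ and $L^-$. The definitions give
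\begin{equation}
\begin{gathered}
m_n(h)\,c_i^+(h)=m_n(h+e_i)\,c_i^-(h+e_i),\\
\sum_i(c_i^+-c_i^-)=\lambda:=2\sinh\tl-2\sinh\tr .
\end{gathered}\label{eq:flux}
\end{equation}
In particular, the product measure is stationary for the slopes when $\tl=\tr$.

Give each column a unit Poisson process of points $(\tau,y)\in\Rb_+^2$, and add a brick at time $\tau$ if the mark $y$ is below the current rate. This coupling preserves the order of heights. It also preserves the order of slopes, if the parameters are ordered in the same way. So the slopes of a system started from a step measure stay between those of two stationary systems.

By a union bound over the jumps of these two systems, all rates stay below $\sqrt n$ up to a given time $\tau$, except with probability $O(n^{-2})$. A discrepancy between the systems of sizes $n$ and $n+1$ then advances by one column only at a point with mark $O(\sqrt n)$. It travels distance $n/2$ with probability at most $(C\tau/\sqrt n)^{n/2}$. By Borel--Cantelli the finite systems converge, and their limit is the infinite system. (See \cite{brss} for another construction.) Its rates on $[-n,n]\times[0,\tau]$ are $O(\sqrt n)$.

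Call a wall \emph{tame} if an evolution with this last property starts from it almost surely. The same discrepancy argument shows that such an evolution is unique and monotone in the initial wall. All random walls below are almost surely tame.

\subsection{The scaling}

Fix $\te$, put $u=u(\te)$, and assume
\[
J'':=J''(u)>0 .
\]
This holds near $\te=0$ for every $r$ \cite{bal}. Write $\mu=\mu^{(\te)}$ and $\bar\om_i=\om_i-u$. Let $\chi$ be the variance of $\mu$, and $V=J'(u)$. For small $\ve>0$ the units of length and time are
\[
\ell=\frac2{\chi\ve^2},\qquad \Theta=\frac2{J''\chi^2\ve^3}.
\]
The rescaled wall is
\[
H^\ve_t(x_i)=\ve\bigl(h_i(\Theta t)+ui-J(u)\Theta t\bigr),\qquad x_i=\frac{i-V\Theta t}\ell ,
\]
interpolated linearly. Under the product measure with parameter $\te+A\ve$, its increments converge to those of $\sqrt2B(x)-2Ax$. Convergence of functions is always locally uniform. Constants do not depend on $\ve$.

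\section{Valleys and hills}\label{sc:val}

\subsection{Monotone densities}

Let $\kappa=\tl-\tr$. Let $m$ be the infinite measure on walls which gives weight $e^{\kappa k}$ to $\{h_0=k\}$ and the step measure to the slopes. Its finite marginals are multiples of $m_n$. Moving the step therefore changes $m$ by a constant factor only. Call $F>0$ \emph{$K$-regular} if
\[
|\log F(h)-\log F(h')|\le K\ve\sup_i|h_i-h_i'| .
\]

\begin{pr}\label{pr:dens}
If the wall has distribution $F_0\,m$ at time $0$, then it has distribution $F_\tau\,m$ at time $\tau$, where $F_\tau=e^{-\lambda\tau}e^{\tau L^-}F_0$. Hence $F_\tau$ inherits from $F_0$ each of the following properties: being decreasing, being increasing, being $K$-regular.
\end{pr}
\begin{proof}
In finite volume, \eqref{eq:flux} says that the adjoint of $L^+$ with respect to $m_n$ is $L^--\lambda$. The resulting identity of two-time distributions passes to the limit $n\to\infty$. The reversed evolution preserves order and commutes with vertical shifts, so it also contracts the supremum distance.
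\end{proof}

Take $\tl=\te+A\ve$, $\tr=\te-A\ve$ and the probability density
\[
F_0=\text{const}\cdot e^{-|\kappa h_0|-\kappa h_0}f(H_0^\ve).
\]
Here $f$ is a fixed Lipschitz function of finitely many values of $H^\ve_0$, bounded between two positive constants. We call this initial law a \emph{valley} if $A>0$ and $f$ is decreasing, and a \emph{hill} if $A<0$ and $f$ is increasing. Then $F_\tau$ is decreasing for a valley, increasing for a hill, and $K$-regular with a fixed $K$.

For $f=1$, the function $H_0^\ve$ converges in law to $\sqrt2B(x)+2A|x|$ plus an independent constant with a positive density. Comparison of the slopes with stationary ones gives the following, uniformly in $t$ and small $\ve$. The functions $H^\ve_t-H^\ve_t(0)$ are tight, and
\begin{equation}
\begin{gathered}
\Ev\sup_{|y|\le R}e^{p|H^\ve_t(y)-H^\ve_t(0)|}\le e^{C_p(1+R)},\\
\sup_x\bigl(H^\ve_t(x)-H^\ve_t(0)-(2|A|+1)|x|\bigr)\quad\text{is tight.}
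\end{gathered}\label{eq:mom}
\end{equation}
The same is true in finite volume.

\subsection{A determinantal inequality}

Consider a second finite wall $g$, with parameters $\tl'>\tl$ and $\tr'<\tr$. Primes denote the objects belonging to it. For $-n<i\le n$ put
\[
D_i=w(h_{i-1}-h_i)\,w(g_{i-1}-g_i)-w(h_{i-1}-g_i)\,w(g_{i-1}-h_i).
\]
For $i=-n$ and $i=n+1$ put $D_i=W_i(h)W_i'(g)-W_i(g)W_i'(h)$. Let
\[
U_i=\frac{D_i}{W_i(h)W'_i(g)},\qquad U(h,g)=\mathbf 1\{h<g\}\prod_iU_i .
\]
For $h\le g$ and an inner index,
\begin{equation}
U_i=1-\exp\Bigl(-\sum_{a=h_{i-1}}^{g_{i-1}-1}\ \sum_{a'=h_i}^{g_i-1}\log\frac{r(a-a'+1)}{r(a-a')}\Bigr).\label{eq:Ui}
\end{equation}
At the left end $U_{-n}=1-e^{-(\tl'-\tl)(g_{-n}-h_{-n})}$, and similarly at the right end. So each $U_i$ lies in $[0,1]$, decreases in $h$ and increases in $g$.

\begin{pr}\label{pr:km}
Let $h$ evolve as the finite system and $g$, independently, as the reversed system. Suppose that their initial laws have decreasing regular densities with respect to $m_n$ and $m_n'$, and that their initial slopes have bounded densities with respect to step measures. Then
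\[
\Ev\,U(h(\tau),g(0))\le\Ev\,U(h(0),g(\tau)).
\]
\end{pr}
\begin{proof}
Let $F$ be the density of $h(s)$ and $G$ that of $g(\tau-s)$. Both are decreasing. With $M=\prod_iD_i$, and sums over $y=(h,g)$ with $h<g$,
\begin{equation}
\frac{\mathrm d}{\mathrm ds}\Ev\,U(h(s),g(\tau-s))=\sum M\bigl[(L^-F)G-F(L'^+G)-(\lambda+\lambda')FG\bigr].\label{eq:der}
\end{equation}
If $e$ adds a brick to column $i$ of one of the walls, define the flow
\[
I(y,y+e)=\bigl[D_i(y+e)D_{i+1}(y)+D_i(y)D_{i+1}(y+e)\bigr]\prod_{j\ne i,i+1}D_j(y).
\]
It vanishes if the walls touch in $y$ or in $y+e$. The outflow minus the inflow at $y$ equals
\[
\sum_j\Bigl(\prod_{k\ne j}D_k(y)\Bigr)\sum_e\bigl[D_j(y+e)-D_j(y-e)\bigr].
\]
For inner $j$ the last sum is zero, because raising $a$ in $w(a-a')$ is the same as lowering $a'$. The two ends contribute $(\lambda+\lambda')M$. Hence the last term of \eqref{eq:der} is
\[
\sum_{y,e}I(y,y+e)\bigl[FG(y+e)-FG(y)\bigr].
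\]
All sums converge absolutely, since $U_i\le1$, the densities are regular and the rates are integrable.

Now collect the terms of one edge. If $e$ raises $h_i$, the coefficient of $FG(y+e)-FG(y)$ is $I(y,y+e)-M(y+e)c_i^-(h+e_i)$. This would be zero if the factors $U_i,U_{i+1}$ in $I$ were both evaluated at $y+e$. They are larger at $y$, so the coefficient is nonnegative. If $e$ raises $g_i$, the coefficient is $I(y,y+e)-M(y)c_i'^+(g)$. It is nonnegative because now the factors are larger at $y+e$. Since $FG$ is decreasing, \eqref{eq:der} is nonpositive.
\end{proof}

\section{Comparison with the stochastic heat equation}\label{sc:she}

\subsection{A replacement lemma}

Let $n=\lfloor\ell\rfloor$, let $\om_1,\dots,\om_{3n}$ be independent with law $\mu$, and put $H_i=-\ve\sum_{j\le i}\bar\om_j$. Let $N>0$ be a function of these variables with $\Ev N=1$. Let $1+a_i(\om)$ be the factor by which $N$ changes when $\om_i$ is increased by one. Assume
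\begin{equation}
|\log N(\om)-\log N(\om')|\le K\max_i|H_i-H_i'|,\qquad\sum_i|a_{i+1}-a_i|\le K\ve.\label{eq:N}
\end{equation}

\begin{lm}\label{lm:bg}
Let $\zeta=\zeta_\ve$ be functions on $\Zb^2$ which, for each $p<\infty$, are bounded in $L^p(\mu\otimes\mu)$ as $\ve\to0$. Suppose that their mean under $\mu^{(\te+\alpha)}\otimes\mu^{(\te+\alpha)}$ is $O(\ve^3)$ for $|\alpha|\le\ve$. Then, for fixed $b$ and $K$,
\[
\sum_{i=1}^nz(i/n)\,\Ev\bigl[Ne^{bH_{i-1}}\zeta(\om_i,\om_{i+1})\bigr]\to0,
\]
uniformly in $N$ and in functions $z$ with $|z|,|z'|\le1$.
\end{lm}
\begin{proof}
By \eqref{eq:N}, $|a_i|\le C\ve$ and $N\le Ce^{K\max|H_i|}$. So $N$ is bounded in every $L^p$. We may assume $\Ev\zeta=0$. For a centred function $\psi$ of one variable, summation by parts gives
\[
\Ev\,\psi(\om)\Gamma(\om)=\Ev\,\hat\psi(\om)\bigl[\Gamma(\om+1)-\Gamma(\om)\bigr],\qquad
\hat\psi(k)=\sum_{j>k}\psi(j)\frac{\mu(j)}{\mu(k)} .
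\]
The map $\psi\mapsto\hat\psi$ is bounded on $L^p$ for $1<p<\infty$. This follows from Young's inequality and the geometric decay of $\mu$, using the complementary sum when $k<0$.

Write $\zeta=\zeta_1(\om_1)+\zeta_2(\om_1,\om_2)$, with $\zeta_2$ centred in $\om_2$. Transform $\zeta_2$ in its second variable, and put $\hat\zeta=\hat\zeta_1+\hat\zeta_2$. At parameter $\te+\alpha$, the mean of $\zeta$ is $e^\alpha-1$ times the mean of $\hat\zeta$. Expanding at $\alpha=\pm\ve$ gives
\begin{equation}
\Ev\hat\zeta=O(\ve^2),\qquad\operatorname{Cov}(\hat\zeta,\om_1+\om_2)=O(\ve).\label{eq:orth}
\end{equation}
In the sum of the lemma, summation by parts replaces $\zeta$ by $a_i\hat\zeta_1+a_{i+1}\hat\zeta_2$. Changing $a_{i+1}$ to $a_i$ costs $O(\ve n^{1/4})$, by \eqref{eq:N} and the moment bounds. Centring $\hat\zeta$ costs $O(n\ve^3)$. We are left with
\[
\Ev\,N\sum_ia_i\,z(i/n)\,e^{bH_{i-1}}\hat\zeta(\om_i,\om_{i+1}),\qquad\Ev\hat\zeta=0 .
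\]

Without the factors $a_i$, the even and the odd terms form two martingales. Cut the range into blocks of length about $\eta n$. We make two replacements, and bound each by Abel summation, \eqref{eq:N} and Burkholder's inequality. First, freeze $z(i/n)e^{bH_{i-1}}$ at the start of each block. This costs $O(\eta^{1/2})$. Second, in each block replace $a_i$ by the average of the $a_j$ over the next block, with its first site left out. This costs $O(\eta^{1/4})$, because the largest partial sum within any block has $L^4$ norm $O(\eta^{1/4}n^{1/2})$.

If $\Gamma$ does not depend on $\om_j$, then $\Ev Na_j\Gamma=\Ev N(e^{-\te}r(\om_j)-1)\Gamma$. A block therefore contributes a bounded multiple of
\[
\Ev\Bigl[Ne^{bH_{i_0}}\cdot\ve\sum_i\hat\zeta(\om_i,\om_{i+1})\cdot\frac\ve\eta\sum_j\bigl(e^{-\te}r(\om_j)-1\bigr)\Bigr],
\]
where $i_0$ precedes the block and the two sums involve disjoint sites. Fix $\eta$. Along subsequences, the path $H$ and the two sums have a joint Gaussian limit, and $N$ converges to a function of the path by the equicontinuity in \eqref{eq:N}. By \eqref{eq:orth}, the limit of the first sum is centred and independent of all the rest. Higher moments are bounded, so the expectation tends to zero. Finally let $\eta\to0$.
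\end{proof}

\subsection{The Cole--Hopf transformation}

Fix $b>0$. For a smooth function $Z$ put
\[
\br Z_t=\frac1\ell\sum_ie^{bH^\ve_t(x_i)}Z(x_i),\qquad\mathcal AZ=\frac1{4b}Z''+\frac{b^3}{12}Z .
\]
For $Z\ge0$ and a large enough constant $C$, let
\[
[Z]=1+\sup_xe^{C|x|}\sum_{j\le3}|Z^{(j)}(x)|\Big/\inf_y\frac1\ell\sum_iZ(y+i/\ell).
\]
Let $\Phi(z)=\vp(\log z)$, where $\vp'>0$, $|\vp''|+|\vp'''|\le C\vp'$, and $\vp$ grows at most quadratically.

\begin{pr}\label{pr:gen}
For a valley and some fixed $k$,
\[
\frac{\mathrm d}{\mathrm dt}\Ev\,\Phi(\br Z_t)\le\Ev\Bigl[\Phi'\,\br{\mathcal AZ}_t+\frac b2\Phi''\,\br{e^{bH^\ve_t}Z^2}_t\Bigr]+o(1)\,[Z]^k\,\bigl\|\vp'(\log\br Z_t)\bigr\|_2 .
\]
Here $\Phi'$ and $\Phi''$ are evaluated at $\br Z_t$, and $o(1)$ is uniform in $t$ and $Z\ge0$ as $\ve\to0$. For a hill the opposite inequality holds, with an error of the same size.
\end{pr}
\begin{proof}
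Put $\beta=b\ve$ and $\nu=J''/\beta$. Let $\Pi_i$ resample $h_i$ from its conditional law under $m$, given the other heights. Let $d_i$ be the resulting change of $h_i$. By exchangeability, $\Pi_id_i=(\om_i-\om_{i+1})/2$, and $\Pi_id_i^2$ has mean $\chi$ under $\mu\otimes\mu$.

For a valley the density is decreasing, while $\Phi(\br Z)$ is increasing. Chebyshev's inequality in the variable $h_i$ gives $\Ev(\Pi_i-1)\Phi(\br Z)\ge0$. So adding $\nu\sum_i(\Pi_i-1)$ to the generator gives an upper bound for the derivative. For a hill it gives a lower bound. It remains to evaluate this bound.

Expand $\Phi$ by Taylor's formula. By Jensen's inequality and \eqref{eq:mom}, the ratio $e^{bH^\ve_t(x)}\ell^{-1}\sum_iZ(x_i)/\br Z_t$ has $L^p$ norm at most $C_p[Z]e^{C_p|x|}$. This accounts for the form of the error terms below. The second order terms of the original generator are $O(\Theta\beta^2/\ell)=O(\ve)$, and the third order terms of the resampling are smaller.

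On any interval of $O(\ell)$ sites, the slopes have a density with respect to the product of $\mu$ which satisfies the first condition of \eqref{eq:N}. It is therefore bounded in $L^p$. By the law of large numbers we may replace $\Pi_id_i^2$ by $\chi$ in the second order terms of the resampling. Since $\nu\Theta\beta^2\chi/\ell=b$, they give the $\Phi''$ term.

For the first order terms, define a function of $(\om_i,\om_{i+1})$ by
\begin{multline*}
\Xi_i=(e^\beta-1)\bigl(r(\om_i)+r(-\om_{i+1})\bigr)-\beta J(u)+V\bigl(e^{-\beta\bar\om_{i+1}}-1\bigr)+\nu\bigl(\Pi_ie^{\beta d_i}-1\bigr)\\
-\frac\nu2\bigl(e^{\beta\bar\om_i}+e^{-\beta\bar\om_{i+1}}-2\bigr)-\frac{J''\chi^2\beta^3}{24}.
\end{multline*}
The first line comes from growth, centring, the motion of the frame and resampling. The frame term is obtained by summation by parts, with error $O(\Theta/\ell^2)=O(\ve)$. The second line subtracts a discrete Laplacian of $e^{bH}$ and a constant. We have $\nu\Theta/(2\ell^2)=1/(4b)$ and $\Theta J''\chi^2\beta^3/24=b^3/12$. Up to $O(\ve)$, the first order terms are therefore
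\begin{equation}
\Ev\,\Phi'\br{\mathcal AZ}_t+\frac\Theta\ell\sum_iZ(x_i)\,\Ev\bigl[\Phi'e^{bH_t^\ve(x_i)}\Xi_i\bigr].\label{eq:first}
\end{equation}

We apply Lemma \ref{lm:bg} to $\zeta=\beta^{-1}e^{-\beta\bar\om_i}\Xi_i$. The terms of order one in $\Xi_i$ cancel, so $\zeta$ is bounded in $L^p$. At parameter $\te+\alpha$, the factor $e^{-\beta\bar\om_i}$ changes the parameter of site $i$ to $\te+\alpha-\beta$. Under this pair of parameters the resampling term has mean zero. Let integrals run from $\te+\alpha-\beta$ to $\te+\alpha$, and put $\Lambda=\int(u(s)-u)\di s$. The mean of $\Xi_i$ is exactly
\[
\int\bigl(J(u(s))-J(u)\bigr)\di s+V(e^{-\Lambda}-1)-\nu(\cosh\Lambda-1)-\frac{J''\chi^2\beta^3}{24}.
\]
Up to $O(\ve^4)$, the first two terms give $\frac12J''\chi^2\beta\,[(\alpha-\beta/2)^2+\beta^2/12]$, and the third gives $-\frac12J''\chi^2\beta\,(\alpha-\beta/2)^2$. Hence the mean of $\zeta$ is $O(\ve^3)$.

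Cut $\Zb$ into intervals $(i_0,i_0+n]$. For each of them, weight the law of the wall by $\Phi'e^{bH^\ve_t(x_{i_0})}$ and normalise. Let $N$ be the resulting density of the $3n$ slopes after $i_0$. To compute it, place the step of $m$ at $i_0$, and integrate out the heights up to $i_0$ and the later slopes. Increasing $\om_i$ then lowers all columns from $i$ on by one. The changes of $\log F_{\Theta t}$ and of $\log\br Z_t$ under this operation are $O(\ve)$ and \emph{monotone in $i$}. Also, $\log\Phi'$ is a Lipschitz function of $\log\br Z_t$. Together with regularity, this gives both parts of \eqref{eq:N}, and they are preserved by the integration. Since $\Theta\beta/\ell$ is constant, the lemma bounds the sum in \eqref{eq:first} by the stated error.
\end{proof}

Take $\vp(y)=\log^2(1+e^y)$, for which $\vp'\le2\sqrt\vp$, and a fixed compactly supported $Z$. Gronwall's lemma and \eqref{eq:mom} show that, for a valley,
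\begin{equation}
\limsup_{\ve\to0}\ \sup_{t\le T}\Ev\bigl(H^\ve_t(0)^+\bigr)^2<\infty.\label{eq:ui}
\end{equation}

\section{The scaling limit}\label{sc:lim}

\subsection{Known facts}

Let $\mathcal L$ be the directed landscape \cite{dov}. The KPZ fixed point started from $f$ is
\[
\mathcal K_tf(x)=\sup_y\bigl(f(y)+\mathcal L(y,0;x,t)\bigr).
\]
We use the following results.

\smallskip\noindent(F1) $\mathcal L$ is continuous, stationary in space and time, and has independent increments in time which compose by the above formula. Its law at time $t$ is symmetric in $x$ and $y$. For $t\ge t_0>0$,
\[
\bigl|\mathcal L(y,0;x,t)+(x-y)^2/t\bigr|\le Ct^{1/3}\log^2(2+|x|+|y|+t),
\]
with a random $C$ that has all moments \cite{dov}.

\smallskip\noindent(F2) Let $\partial_tZ=\mathcal AZ+\sqrt b\,Z\xi$, with $\xi$ space-time white noise. The solution is given by a positive random kernel whose law is symmetric in its two arguments. Let $Z_0\ge0$ be continuous, compactly supported and nonzero. Then, on bounded time intervals, $Z_t$ is continuous, the moments of $Z_t(x)$ have Gaussian decay in $x$, and $\int Z_t$ has bounded negative moments \cite{akq,mf}.

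\smallskip\noindent(F3) Let $Z_0=e^{bf}$, with $f$ continuous and $|f(x)|\le C(1+|x|)$. Then $b^{-1}\log Z_t\to\mathcal K_tf$ in law as $b\to\infty$ \cite{qs,vir,wu}.

\smallskip\noindent(F4) Let $B_1,B_2$ be independent two-sided Brownian motions with unit variance and drifts $0$ and $2$. Put
\[
G^-=B_1-B_2,\qquad G^+(x)=G^-(x)+2\sup_{y\le x}B_2(y).
\]
The joint law of the increments of $G^-$ and $G^+$ is preserved by $\mathcal K_t$. This pair is a marginal of the stationary horizon \cite{bss}.

\subsection{Convergence to the KPZ fixed point}

For a valley or a hill, let $v$ be the limit in law of $H_0^\ve$. Fix $t>0$, and let $H$ be a subsequential limit in law of $H^\ve_t$. For now we allow $H\equiv\pm\infty$.

\begin{pr}\label{pr:one}
For a valley, a continuous function $g$ and $R\le\infty$,
\[
\Pv(H\le g\text{ on }(-R,R))\ge\Pv(\mathcal K_tv\le g\text{ on }(-R,R)).
\]
For a hill the opposite inequality holds.
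\end{pr}
\begin{proof}
It suffices to take $R<\infty$. Let $Z$ be as in (F2), independent of the wall. Take $Z_0=e^{-bg}\psi$, where $\psi\ge0$ is continuous and positive exactly on $(-R,R)$. Let $Z^\delta=j_\delta*Z$, with $j_\delta$ a smooth symmetric mollifier of compact support. Put $\Phi(z)=z/(1+z)$.

Differentiate $\Ev\Phi(\br{Z^\delta_{t-s}}_s)$ in $s$, using Proposition \ref{pr:gen} for the wall and It\^o's formula for $Z$. The terms with $\mathcal A$ cancel. The error term vanishes as $\ve\to0$, because $[Z^\delta]$ has bounded moments by (F2). There remains
\[
\frac b2\,\Ev\,\Phi''\Bigl[\br{e^{bH^\ve_s}(Z^\delta)^2}_s-\int Z(y)^2\,\br{j_\delta(\cdot-y)}_s^2\di y\Bigr].
\]
This tends to zero as $\ve\to0$ and then $\delta\to0$. Indeed, both terms approximate $\int e^{2bH^\ve_s}Z^2$, and uniform integrability follows from $|\Phi''(z)|\le2z^{-2}$, \eqref{eq:mom} and (F2). Thus, for a valley,
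\[
\Ev\,\Phi\Bigl(\int e^{b(H-g)}\psi\Bigr)\le\Ev\,\Phi\Bigl(\int e^{bv}Z_t\Bigr)=\Ev\,\Phi\Bigl(\int\widetilde Z_t\,e^{-bg}\psi\Bigr).
\]
Here $\widetilde Z$ is the solution started from $e^{bv}$, and we used the symmetry of the kernel. Let $b\to\infty$ and apply (F3). Ties are removed by adding small constants to $g$. The case of a hill is the same.
\end{proof}

\begin{tm}\label{tm:kpz}
Suppose that the initial walls are tame, $|H^\ve_0(x)|\le C(1+|x|)$, and $H^\ve_0$ converges to a continuous function $f_0$. Then $H^\ve_t\to\mathcal K_tf_0$ in law for every $t>0$.
\end{tm}
By conditioning, the theorem also applies to random initial walls which converge in law, with a tight $C$.

\begin{proof}
Let $h$ start from a valley with parameter $A$, and let $\tau=\Theta t$. Let $g$ start from an independent valley with parameter $A+1$, translated to the origin of the frame of $H^\ve_t$. Call the two rescaled initial limits $v$ and $v'$. Let $g$ follow the reversed dynamics.

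Then $-g$ is a bricklayers' process started from a hill around the parameter $-\te$. This parameter has the same $\chi$ and $J''$, and speed $-V$. Let $H'$ be a subsequential limit of that process at time $t$. We claim that
\begin{equation}
\Pv(\mathcal K_tv\le v')\le\Pv(H\le v')\le\Pv(H'\le-v)\le\Pv(\mathcal K_t(-v')\le-v),\label{eq:chain}
\end{equation}
where the two sides of each event are independent. The outer inequalities are Proposition \ref{pr:one}.

For the middle one use Proposition \ref{pr:km}. Take $n=n(\ve)$ so large that, with probability tending to one, the finite and infinite systems agree for $|x|\le1/\ve$. Since $U\le\mathbf 1\{h<g\}$,
\[
\limsup\Ev\,U(h(0),g(\tau))\le\Pv(H'\le-v).
\]
On the other hand, $v'$ is steeper than the bound in \eqref{eq:mom}, and its height has a density. So, with asymptotic probability $\Pv(H\le v')-o(1)$ as $\eta\to0$, we have $g_i(0)-h_i(\tau)\ge\eta(1+|x_i|)/\ve$ for all $i$. As $r$ is nonconstant, one diagonal of the sum in \eqref{eq:Ui} has positive terms. For inner indices this gives
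\[
1-U_i\le C\exp\bigl(-c\min(g_{i-1}-h_{i-1},\,g_i-h_i)+c|\om_i|\bigr).
\]
The slopes have exponential tails, and the two end factors tend to one. So $U\to1$ in probability on this event, and \eqref{eq:chain} follows.

The two ends of \eqref{eq:chain} are equal by the symmetry in (F1). By Proposition \ref{pr:one}, $\Pv(H\le g)=\Pv(\mathcal K_tv\le g)$ for almost every value $g$ of $v'$. Let $g_0$ be continuous. With positive probability, $v'$ is below $g_0+\eta$ on $[-R+\eta,R-\eta]$, above $g_0$ on $[-R,R]$, and above $C+(2A+1)|x|$ outside $[-R,R]$. Here $C$ is as large as we like. With \eqref{eq:mom}, letting $C\to\infty$ and $\eta\to0$ gives equality in Proposition \ref{pr:one} for $g_0$. These probabilities determine the law, so $H$ has the law of $\mathcal K_tv$. In the same way $H'$ has the law of $\mathcal K_t(-v')$, using that the latter decreases faster than $-v$.

The allowed weights $f$ span a measure-determining class. We conclude that $(H_0^\ve,H_t^\ve)\to(v,\mathcal K_tv)$ jointly, for valleys and hills with $|A|>1$.

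Now take the data of the theorem. Choose continuous $f_2>f_1>f_0$, equal to $(C+3)(1+|x|)$ and $(C+1)(1+|x|)$ for large $|x|$. A valley with $2A=C+2$ lies between $f_1$ and $f_2$ with a probability that has a positive limit. Conditioned on this event, it lies above our wall for small $\ve$. At time $t$ it converges to a function between $\mathcal K_tf_0$ and $\mathcal K_tf_2$. A conditioned hill gives a similar bound from below. Let $f_2$ and its lower counterpart tend to $f_0$, with a common linear bound. By (F1), the limit laws of the two ordered bounds both tend to the law of $\mathcal K_tf_0$. The theorem follows.
\end{proof}

\subsection{The stationary shock of the limit}

The next construction is the continuum form of the one in \cite{fks}. For the KPZ equation see \cite{ds}. Note that (F1) implies the following. If $f$ is continuous and $f(x)/|x|\to2$, then almost surely, as $T\to\infty$,
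\begin{equation}
\min\mathcal K_Tf=T+o(T),\qquad\sup_x\sup_{|y|\le R}\mathcal L(y,0;x,T)=o(T).\label{eq:forget}
\end{equation}
So for large $T$, the function $\mathcal K_Tf$ is unaffected by a given bounded change of $f$ on $[-R,R]$.

\begin{pr}\label{pr:S}
The process \eqref{eq:S} can be written as $S=G^-\vee G^+$, where $G^\pm(0)=0$, $G^+-G^-$ is nondecreasing and $G^\pm(x)/x\to\pm2$, in such a way that the law of $(\mathcal K_tG^-,\mathcal K_tG^+)$, seen from the point where the graphs meet, does not depend on $t$. Moreover $\Ev\min\mathcal K_tS\le t$.
\end{pr}
\begin{proof}
Take the pair in (F4) under the Palm measure of $\mathrm d(G^+-G^-)$, and shift both functions to vanish at $0$. This means viewing $B_2$ from a first passage time. To the left of it, $-B_2$ is a three-dimensional Bessel process with drift $2$, by Williams' time reversal \cite{wil}. To the right, $2\sup B_2-B_2$ is an independent copy, by the theorem of Rogers and Pitman \cite{rp}. Hence $G^-\vee G^+$ has the law of $S$.

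For the original pair, let $x_t(a)$ be the point where $\mathcal K_tG^+-\mathcal K_tG^-$ equals $a$. It is unique for almost every $a$. Consider the image of Lebesgue measure under $a\mapsto(x_0(a),x_t(a))$, weighted by a function of the evolved pair seen from $x_t(a)$. Its mean is invariant under diagonal translations. So it gives equal mass to $[0,1]\times\Rb$ and $\Rb\times[0,1]$. With (F4), this is the claimed stationarity.

It follows that the increments of $\min\mathcal K_tS$ are stationary. Their positive parts are integrable by (F1). The ergodic theorem and \eqref{eq:forget} give $\Ev\min\mathcal K_tS=t+\Ev\min S\le t$.
\end{proof}

\section{The shape of weak shocks}\label{sc:main}

\subsection{The wall as seen from its lowest point}

Start the model from the step measure with
\[
\tl=\te+\ve,\qquad\tr=\te-\ve,
\]
and $h_0=0$. As in \cite{sy}, we locate the shock by the minimum of the centred height. Let $X(\tau)$ be the leftmost minimiser of $i\mapsto h_i(\tau)+ui$, and define
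\[
Y^\ve_\tau(i/\ell)=\ve\bigl(h_{X(\tau)+i}(\tau)-h_{X(\tau)}(\tau)+ui\bigr),
\]
interpolated linearly. The process $S$ has an almost surely unique minimiser $x_*$. Put $S^\circ(x)=S(x_*+x)-S(x_*)$.

\begin{tm}\label{tm:main}
Let $r$ be any rate function as in section \ref{sc:model}, and let $J''(u(\te))>0$. Let $\sigma$ be independent of the process and uniform on $[0,\tau_\ve]$, where $\ve^3\tau_\ve\to\infty$. Then $Y^\ve_\sigma$ converges in law to $S^\circ$ as $\ve\to0$.

In particular, for each $\ve$ take any limit point of the time-averaged laws of $Y^\ve$ as time tends to infinity. These laws converge to the law of $S^\circ$.
\end{tm}
\begin{proof}
The second assertion follows from the first, since $\tau_\ve$ may grow arbitrarily fast. Write $Y^\ve=Y^\ve_\sigma$. We use a standard consequence of Holley's inequality \cite{hol}. A walk or bridge with log-concave steps, conditioned to stay above a floor, increases stochastically with its endpoints and its floor. It decreases stochastically when weighted by a decreasing function.

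\smallskip\noindent\emph{Step 1: the form of the limit points.}
Apply Proposition \ref{pr:dens} to $F_0=e^{-\kappa h_0}$. Then $F_\tau m$ is the counting measure on the height of a column, times the law of the slopes at time $\tau$. The function $F_\tau$ is decreasing and $2$-regular. Move the step of $m$ to $z$, restrict to $\{X=z,\ h_z=0\}$, translate by $-z$, sum over $z$ and average over $\tau$.

This shows that $Y^\ve$ has a decreasing density with respect to the law of the following process $\widetilde Y^\ve$: the rescaled wall under the step measure, conditioned to be positive on the left and nonnegative on the right. The logarithm of the density is $2$-Lipschitz in the supremum norm. Both properties pass to the marginal on $[-R,R]$. Indeed, raising the starting point of a conditioned walk by one raises the walk stochastically, and by at most one.

On each half-line $\widetilde Y^\ve$ converges to the process $\sqrt2B(x)+2x$ conditioned to stay positive, that is, to
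\[
\mathrm d\widetilde Y=2\coth\widetilde Y\di x+\sqrt2\di B,\qquad\widetilde Y(0)=0 .
\]
To see this, note that the conditioned walk reaches a level $\eta>0$ no later than the free walk. The overshoot is negligible, since steps have exponential tails and the condition has probability at least $c\ve$. From then on the condition has probability bounded below, so Donsker's theorem applies. The same argument bounds the exponential moments of $\sup_{|x|\le R}\widetilde Y^\ve$ and the moments of $\sup_x(\widetilde Y^\ve-3|x|)$. These bounds pass to $Y^\ve$ by domination.

By Arzel\`a--Ascoli, along a subsequence $Y^\ve$ converges in law to some $Y$. On each $[-R,R]$, $Y$ has a density with respect to $\widetilde Y$ with the same two properties. Adding a nondecreasing function $k$ with $k(0)=0$ to the driving path raises $\widetilde Y$ by an amount between $0$ and $\sqrt2k$. So the Malliavin derivative of the logarithm of the density lies in $[-2\sqrt2,0]$. The Clark--Ocone formula and Girsanov's theorem give, on each half-line,
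\begin{equation}
\mathrm dY=(2\coth Y-q)\di x+\sqrt2\di B,\qquad0\le q\le4.\label{eq:sde}
\end{equation}
The two Brownian motions are independent, and $q$ is adapted to the filtration which reveals both sides at equal speed.

\smallskip\noindent\emph{Step 2: the bottom rises at least at unit speed.}
We show that
\begin{equation}
\Ev\inf\mathcal K_TY\ge T\qquad\text{for all }T>0.\label{eq:speed}
\end{equation}
Let $M_t=\min H^\ve_t$. Our wall lies above two stationary walls $H^{\mathrm l},H^{\mathrm r}$ with parameters $\tl,\tr$, which initially agree with it on the left and on the right. Their drifts tend to $-2$ and $2$. Using the first for $x\le0$ and the second for $x\ge0$,
\[
\Ev M_t\ge\Ev\bigl[H^{\mathrm l}_t(0)\wedge H^{\mathrm r}_t(0)\bigr]-C .
\]
Both heights have mean $t+O(\ve(1+t))$. Each is a sum of stationary increments over periods of length $T'$, up to a remainder and negligible rounding. The mean absolute deviation of an increment is twice the mean of its positive deviation. By Theorem \ref{tm:kpz}, \eqref{eq:ui} and (F1), its limit as $\ve\to0$ is $o(T')$. Therefore $\Ev M_t\ge(1-o(1))t$ whenever $\ve\to0$ and $t\to\infty$.

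With $s=\sigma/\Theta$ and $t=\tau_\ve/\Theta$, this and \eqref{eq:ui} give
\[
\Ev(M_{s+T}-M_s)=\frac1t\int_0^T\Ev(M_{t+a}-M_a)\di a\ge T-o(1).
\]
The difference $M_{s+T}-M_s$ is at most the minimum over $[-R,R]$ of the wall grown from $Y^\ve$ for time $T$. The positive part of that minimum is bounded in $L^2$, by \eqref{eq:ui} and comparison with a raised valley with $A=2$. Apply Theorem \ref{tm:kpz} and let $R\to\infty$ to obtain \eqref{eq:speed}.

\smallskip\noindent\emph{Step 3: the total drift $\int q$ is finite.}
Let $B^\vee(x)=\sqrt2B(x)+2|x|$, with $B$ from \eqref{eq:sde}. By comparison, $Y\le\widetilde Y\le B^\vee+\gamma$. Here $\gamma$ is the integral of $2(\coth\widetilde Y-1)$ over both half-lines. It has finite mean, since $\widetilde Y$ is a Bessel process with drift and $\Ev\widetilde Y(x)^2=4x^2+6|x|$.

Suppose that $\int_0^\infty q=\infty$ on an event $E$ of positive probability. Then $B^\vee-Y\to\infty$ at $+\infty$ on $E$. Indeed, let $y$ be the last point of $[0,x]$ with $Y(y)\le y+1$. By \eqref{eq:sde},
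\[
B^\vee(x)-Y(x)\ge B^\vee(y)-y+\int_y^xq-C,
\]
and this tends to infinity whether or not $y$ stays bounded.

The Bessel equation for $\rho$ shows that $S$ is a process with the law of $B^\vee$, plus a nonnegative term. So we can couple $Y$ and $S=G^-\vee G^+$ with $B^\vee\le S$. Take the landscape independent of them, and put
\[
\Delta_T=\min\mathcal K_TS+\gamma-\inf\mathcal K_TY\ge0 .
\]
Proposition \ref{pr:S} and \eqref{eq:speed} give $\Ev\Delta_T\le\Ev\gamma$.

On $E$, for every $k$, we have $Y-\gamma\le G^-\vee(G^+-k)$ outside a compact set. By \eqref{eq:forget}, for large $T$,
\[
\Delta_T\ge\min(\mathcal K_TG^-\vee\mathcal K_TG^+)-\min\bigl(\mathcal K_TG^-\vee(\mathcal K_TG^+-k)\bigr)\quad\text{on }E.
\]
By Proposition \ref{pr:S}, the law of the right side does not depend on $T$. It tends to infinity in probability as $k\to\infty$. This contradicts the bound on $\Ev\Delta_T$. The left half-line is treated in the same way.

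Consequently $Y(x)/|x|\to2$. On $|x|\ge1$, both $Y$ and $S$ are It\^o processes whose drift differs from that of $B^\vee$ by an almost surely square integrable function. Their laws on $|x|\ge2$ are therefore absolutely continuous with respect to that of $B^\vee$ \cite[Chapter 7]{ls}. The tail $\sigma$-field of $B^\vee$ is trivial. So the total variation distance between $Y$ and $S$, restricted to $|x|\ge R$, tends to zero as $R\to\infty$. Couple them to agree there. By \eqref{eq:forget},
\begin{equation}
\bigl\|\operatorname{Law}(\mathcal K_TY)-\operatorname{Law}(\mathcal K_TS)\bigr\|_{\mathrm{TV}}\to0\qquad\text{as }T\to\infty.\label{eq:tv}
\end{equation}

\smallskip\noindent\emph{Step 4: there are no distant low points.}
We show that, for $0<a<2$,
\begin{equation}
\lim_{R\to\infty}\limsup_{\ve\to0}\Pv\bigl(Y^\ve(x)\le a|x|\text{ for some }|x|\ge R\bigr)=0.\label{eq:far}
\end{equation}
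Choose $a<a'<a''<2$. Let $y$ be the last lattice point with $Y^\ve(y)\le ay$. Condition on a value $y\ge R$ and on the path outside $(0,y)$. By Step 1, the path inside is dominated by a nonnegative bridge whose endpoint is at most $ay$.

The law of a bridge does not depend on the drift of the walk. So this bridge is in turn dominated by the conditioned walk with drift $a'$, further conditioned to be at least $ay$ at $y$. For large $R$ the last condition has probability at least $1/2$. Hence, for large $R$,
\[
\Pv\bigl(Y^\ve(R)\le a''R\bigm|y\ge R\bigr)\ge\tfrac12 .
\]
Since $\Pv(Y(R)\le a''R)\to0$ by Step 3, \eqref{eq:far} follows. The left side is symmetric.

\smallskip\noindent\emph{Step 5: conclusion.}
By \eqref{eq:far}, $Y^\ve$ lies above the stationary walls with parameters $\te\pm\ve/4$, lowered by a tight amount. After a further time $T$, the wall is therefore above $|x|/4-C$, with $C$ tight. So its minimiser is tight. By Theorem \ref{tm:kpz} the wall itself converges to $\mathcal K_TY$.

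Recentring at the minimiser is continuous at functions where the minimiser is unique. By \eqref{eq:tv} and Proposition \ref{pr:S}, the limit laws of $Y^\ve_{\sigma+\Theta T}$ therefore approach the law of $S^\circ$ as $T\to\infty$. But the laws of $\sigma$ and $\sigma+\Theta T$ differ by $\Theta T/\tau_\ve\to0$ in total variation. Hence $Y$ has the law of $S^\circ$.
\end{proof}

\subsection{The defect tracer}

Let two coupled walls start with $h^+_i=h^-_i+\mathbf 1\{i<0\}$. Then $h_i^+(\tau)=h_i^-(\tau)+\mathbf 1\{i<Q(\tau)\}$, where $Q$ is the defect tracer of \cite{bal}. Write $u_{\mathrm l}=u(\tl)$ and $u_{\mathrm r}=u(\tr)$. Give $h^-$ independent slopes, with law $\mu^{(\tl)}$ for $i<0$, law $\mu^{(\tr)}$ for $i>0$, and law
\[
\hat\mu(k)=\frac1{u_{\mathrm l}-u_{\mathrm r}}\sum_{j\le k}\bigl(\mu^{(\tr)}(j)-\mu^{(\tl)}(j)\bigr)
\]
at $0$. This is the initial law introduced in \cite{bn}. For exponential rates and the special strength, it is the stationary measure found in \cite{bal}.

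\begin{tm}
With this initial law, Theorem \ref{tm:main} holds for $h^-$, and the variables $(Q(\sigma)-X(\sigma))/\ell$ are tight as $\ve\to0$.
\end{tm}
\begin{proof}
The wall $h^-$ differs from one with the step measure by a tight number of bricks in supremum norm. This holds initially, and hence at all times. The first claim follows from \eqref{eq:far} and the uniqueness of the minimiser of $S^\circ$.

For the second we adapt the shift argument of \cite{fk}. For $u_{\mathrm r}<v<u_{\mathrm l}$ put $M_v(h)=\min_i(h_i(\tau)+vi)$, with $h_0(0)=0$. Changing the initial law at site $0$ from $\mu^{(\tl)}$ to $\mu^{(\tr)}$ moves the step one site to the left, and raises it by $u_{\mathrm r}$ on average. So it lowers $\Ev M_v$ by $v-u_{\mathrm r}$. Summation by parts at site $0$ gives
\[
\Ev\bigl[M_v(h^+)-M_v(h^-)\bigr]=p:=\frac{v-u_{\mathrm r}}{u_{\mathrm l}-u_{\mathrm r}} .
\]
The difference lies in $[0,1]$. It is $0$ if some minimiser for $h^-$ is at least $Q$, and it is $1$ if some minimiser for $h^+$ is less than $Q$.

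Take $p=1-\eta$ and then $p=\eta$. With probability at least $1-2\eta$, the tracer lies between minimisers for these two values of $v$. After rescaling, the two tilts tend to $\pm2(1-2\eta)$. By \eqref{eq:far}, those minimisers are within $O(\ell)$ of $X$ in probability.
\end{proof}

A weak shock is thus a random valley of width of order $\ve^{-2}$, much wider than the $\ve^{-1}$ given by a viscous conservation law. Once the mean slope is removed, the rates enter its shape only through the variance $\chi$. We have not removed the time average. Nor have we shown that the tracer converges to the point $x=0$ of \eqref{eq:S}, as we expect it does.

\begin{thebibliography}{99}
\small
\bibitem{ach} A. Aggarwal, I. Corwin, M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.
\bibitem{akq} T. Alberts, K. Khanin, J. Quastel. The continuum directed random polymer. \emph{J. Stat. Phys.} 154, 2014.
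\bibitem{bal} M. Bal\'azs. Microscopic shape of shocks in a domain growth model. \emph{J. Stat. Phys.} 105, 2001.
\bibitem{b26} M. Bal\'azs. Semi-open boundary for random walking shocks. arXiv:2607.12795.
\bibitem{bfkr} M. Bal\'azs, Gy. Farkas, P. Kov\'acs, A. R\'akos. Random walk of second class particles in product shock measures. \emph{J. Stat. Phys.} 139, 2010.
\bibitem{bks} M. Bal\'azs, J. Komj\'athy, T. Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 48, 2012; Fluctuation bounds in the exponential bricklayers process. \emph{J. Stat. Phys.} 147, 2012.
\bibitem{bn} M. Bal\'azs, A. L. Nagy. How to initialize a second class particle? \emph{Ann. Probab.} 45, 2017.
\bibitem{brss} M. Bal\'azs, F. Rassoul-Agha, T. Sepp\"al\"ainen, S. Sethuraman. Existence of the zero range process and a deposition model with superlinear growth rates. \emph{Ann. Probab.} 35, 2007.
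\bibitem{bg} L. Bertini, G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{bss} O. Busani, T. Sepp\"al\"ainen, E. Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.} 52, 2024.
\bibitem{dov} D. Dauvergne, J. Ortmann, B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.
\bibitem{djls} B. Derrida, S. Janowsky, J. Lebowitz, E. Speer. Exact solution of the totally asymmetric simple exclusion process: shock profiles. \emph{J. Stat. Phys.} 73, 1993.
\bibitem{dls} B. Derrida, J. Lebowitz, E. Speer. Shock profiles for the asymmetric simple exclusion process in one dimension. \emph{J. Stat. Phys.} 89, 1997.
\bibitem{ds} A. Dunlap, E. Sorensen. Viscous shock fluctuations in KPZ. arXiv:2406.06502.
\bibitem{ejs} E. Emrah, C. Janjigian, T. Sepp\"al\"ainen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. \emph{Probab. Math. Phys.} 4, 2023.
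\bibitem{fk} P. A. Ferrari, C. Kipnis. Second class particles in the rarefaction fan. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 31, 1995.
\bibitem{fks} P. A. Ferrari, C. Kipnis, E. Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. \emph{Ann. Probab.} 19, 1991.
\bibitem{gj} P. Gon\c calves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212, 2014.
\bibitem{hol} R. Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.
\bibitem{km} S. Karlin, J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9, 1959.
\bibitem{ls} R. Liptser, A. Shiryaev. \emph{Statistics of Random Processes I}. Springer, 2001.
\bibitem{mqr} K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227, 2021.
\bibitem{mf} G. Moreno Flores. On the (strict) positivity of solutions of the stochastic heat equation. \emph{Ann. Probab.} 42, 2014.
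\bibitem{qs} J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem{rez} F. Rezakhanlou. Microscopic structure of shocks in one conservation laws. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 12, 1995.
\bibitem{rp} L. C. G. Rogers, J. Pitman. Markov functions. \emph{Ann. Probab.} 9, 1981.
\bibitem{sy} D. Schmid, Z. Yang. Sharp approximations for the stationary measures of the open ASEP II: The coexistence line. arXiv:2610.37636.
\bibitem{vir} B. Vir\'ag. The heat and the landscape I. arXiv:2008.07241.
\bibitem{wil} D. Williams. Path decomposition and continuity of local time for one-dimensional diffusions I. \emph{Proc. London Math. Soc.} 28, 1974.
\bibitem{wu} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
\end{thebibliography}
\end{document}
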